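\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\Cc}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Fast rotation in containers of arbitrary shape]
{On the fast rotation limit of the Navier--Stokes equations in containers of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Navier--Stokes equations with the Coriolis force in a smooth bounded container with a prescribed tangential wall velocity. No symmetry, convexity or smallness of the data is assumed. As the rotation speed tends to infinity, all Leray--Hopf solutions converge weakly, on the spin-up time scale, to the geostrophic flow of Greenspan's formal theory. If the critical set of the depth has measure zero, this holds whenever the Rossby number is small compared with the square root of the Ekman number. In every container we also prove that the stationary solution is unique and stable for fast rotation, identify its limit, and obtain global strong solutions for large well-prepared initial data. The proof uses a Sard-type theorem for the pressure on the equator, and requires no description of the equatorial or Stewartson layers.
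\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^3$ be a bounded domain with $C^\infty$ boundary $M$ and outward unit normal $n$. We write $x=(x',x_3)$ and $e_3=(0,0,1)$, and study the problem
\begin{equation}\label{NSC}
\begin{cases}
\partial_tu-\e\Delta u+\e^{-1}e_3\times u+\alpha(u\cdot\nabla)u+\nabla p=g,& t>0,\ x\in D,\\
\Div u=0,& t>0,\ x\in D,\\
u=a,& t>0,\ x\in M.
\end{cases}
\end{equation}
The force $g\in L^2(D)$ and the wall velocity $a\in C^\infty(M)$ are independent of time, and $a\cdot n=0$. The Ekman number is $E=\e^2$, the Rossby number is $\mathrm{Ro}=\alpha\e\ge0$, and the unit of time is the spin-up time. If $\alpha=\e$, then division by $\e$ and a change of the time unit give the usual system with viscosity $1$, rotation speed $\Omega=\e^{-2}$ and force $\Omega^{1/2}g$. Our aim is to describe the solutions for small $\e$ without restricting the shape of $D$ or the size of the data.

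Let us first review what is known. Without rotation, stationary solutions exist for all tangential data \cite{Te}. For large data they need be neither unique nor stable, as Taylor vortices show \cite{Ve}. When there is no boundary, fast rotation yields global regularity for large data, by Babin, Mahalov and Nicolaenko \cite{BMN} on tori and by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG} in $\R^3$. Konieczny and Yoneda \cite{KY} constructed stationary solutions in $\R^3$ for large forces.

A no-slip wall creates an Ekman layer of thickness $\e$. Between horizontal plates the limit $\e\to0$ was justified by Grenier and Masmoudi \cite{GM} and Masmoudi \cite{Ma}. The stationary problem above a rough bottom was studied in \cite{DP,DG}. Our starting point is the work of Okazaki \cite{Ok}. He proved that, in the half space, any scale-critical force and tangential boundary velocity admit a stationary solution when $\Omega$ is large. His solution is small in a critical norm and is unique among small solutions, and the proof uses explicit Fourier formulas. In a closed container the flow does not become small, because the Ekman layers drive a motion of order one throughout $D$.

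A formal theory of this motion was given by Greenspan and Howard \cite{GH} for symmetric containers and by Greenspan \cite{Gr,GrB} for general ones. The fluid moves in vertical columns along the contours of constant depth, and its speed is set by the friction of the Ekman layers. The expansion behind this theory breaks down on the \emph{equator}
\[
\Sigma=\{y\in M:\ n_3(y)=0\},
\]
which is never empty. There the Ekman layer becomes singular, and vertical shear layers may detach from the wall \cite{St,MDS,Ra}. Moreover, both $\Sigma$ and the depth contours of a smooth container can be very degenerate.

Rigorous results for curved walls concern particular geometries, such as a vertical cylinder \cite{BDG} or a ball \cite{Ro}. The closest to ours is that of Chemin, Fanelli and Gallagher \cite{CFG}. They treat $\alpha=1$, for small well-prepared data, in an ocean whose depth is a function of the distance to a convex island; see also \cite{JDG}. We know of no earlier proof of Greenspan's limit in a general container, even for $\alpha=0$.

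\medskip
\noindent{\bf Simplified statement of the results.}
In every smooth container, rapidly rotating Navier--Stokes flow is governed by Greenspan's linear problem. For data of any fixed size and sufficiently fast rotation, there is exactly one stationary flow, it attracts the weak solutions, and well-prepared flows never become singular.
\medskip

We now fix the notation. We write $\|\cdot\|_p$ for the $L^p$ norm, and $\|\cdot\|$, $(\cdot,\cdot)$ for the norm and inner product of $L^2$. The spaces $L^2_\sigma$ and $V$ are the closures of the solenoidal fields of $C_c^\infty(D)$ in $L^2$ and $H^1$. We put
\[
Y(u)=\e^{1/2}\|\nabla u\|,\qquad
\W(u,\varphi)=\e(\nabla u,\nabla\varphi)+\e^{-1}(e_3\times u,\varphi)+\alpha(u\cdot\nabla u,\varphi).
\]

\begin{dfn}
Let $b\in H^1(D)$ be solenoidal with trace $a$. A \emph{stationary solution} is a field $u\in b+V$ with $\W(u,\varphi)=(g,\varphi)$ for all $\varphi\in V$. A \emph{Leray--Hopf solution} is a field with $u-b\in C_w([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}([0,\infty);V)$ such that $\frac d{dt}(u,\varphi)+\W(u,\varphi)=(g,\varphi)$ for all $\varphi\in V$, and
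\begin{equation}\label{EI}
\tfrac12\|u(t)-b\|^2+\int_s^tY(u)^2\le\tfrac12\|u(s)-b\|^2+\int_s^t\big\{\W(u,b)+(g,u-b)\big\}
\end{equation}
for $s=0$ and almost all $s>0$, and all $t\ge s$.
\end{dfn}

These notions do not depend on $b$. Leray--Hopf solutions exist for every initial value in $L^2_\sigma$.

A \emph{column} is a connected component of the intersection of $D$ with a vertical line. It is \emph{regular} if neither endpoint lies in $\Sigma$. Identifying a column with its lower endpoint, we regard the set $\Cc$ of regular columns as an open subset of $\{n_3<0\}\subset M$. On $\Cc$ we use $x'$ as a local coordinate, so that $dx'=|n_3|\,dS$. Locally the columns are $h_-(x')<x_3<h_+(x')$ with smooth $h_\pm$, and $H=h_+-h_-$ is the \emph{depth}. By Sard's theorem, almost every point of $D$ lies on a regular column, and almost every point of $M\setminus\Sigma$ is an endpoint of one. On $M$ we define
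\[
\kappa=(|n_3|/2)^{1/2},\qquad \Lambda c=\kappa\big(c+\sgn(n_3)\,n\times c\big).
\]
For tangent vectors $c$ we have $\Lambda^2c=n_3\,n\times c$ and $\Lambda c\cdot c=\kappa|c|^2$.

\begin{dfn}
A field $U\in L^2_\sigma$ is \emph{geostrophic} if $e_3\times U=-\nabla\psi$ for some $\psi\in H^1(D)$. Then $\partial_3U=0$, so $U$ has boundary values almost everywhere on $M\setminus\Sigma$. We set $U=0$ on $\Sigma$. We denote by $\G$ the space of geostrophic fields with
\[
\|U\|_\G^2=\int_M\kappa|U|^2\,dS<\infty,
\]
by $\mathcal H$ its closure in $L^2(D)$, and by $\Pi$ the orthogonal projection onto $\mathcal H$.
\end{dfn}

Since $\|U\|^2=\int_\Cc H|U|^2dx'\le C\|U\|_\G^2$, the space $\G$ is complete. Greenspan's problem takes the form
\begin{equation}\label{lim}
\frac d{dt}(U,\Phi)+\int_M\Lambda(U-a)\cdot\Phi\,dS=(g,\Phi)\qquad\text{for all }\Phi\in\G.
\end{equation}
The boundary form is coercive on $\G$. Hence \eqref{lim} has a unique stationary solution $U_\infty\in\G$, and a unique solution $U\in C([0,\infty);\mathcal H)\cap L^2_{\rm loc}([0,\infty);\G)$ for each initial value in $\mathcal H$. Moreover, $U(t)\to U_\infty$ in $L^2$ as $t\to\infty$.

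In part of the first theorem we use the condition
\begin{equation}\label{N}\tag{N}
\{\nabla H=0\}\ \text{has measure zero in }\Cc.
\end{equation}
It holds, for example, for all strictly convex containers and for spherical shells, and it places no condition on $\Sigma$.

\begin{thm}\label{T1}
Let $\e\to0$, and assume either that $\alpha=O(\e)$, or that $\alpha\to0$ and \eqref{N} holds. Let $u^\e$ be any Leray--Hopf solutions of \eqref{NSC} with $u^\e(0)\to u_0$ in $L^2_\sigma$, and let $U$ solve \eqref{lim} with $U(0)=\Pi u_0$. Then $u^\e\rightharpoonup U$ in $L^2((0,T)\times D)$ for every $T$, and
\begin{equation}\label{defect}
\limsup_{\e\to0}\int_0^\infty e^{-t}\|u^\e(t)-U(t)\|^2\,dt\le\|u_0-\Pi u_0\|^2.
\end{equation}
In particular, the convergence is strong if $u_0\in\mathcal H$, for instance if the fluid starts from rest.
\end{thm}

The next two theorems hold in every container.

\begin{thm}\label{T2}
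Let $\alpha=\e$. For all sufficiently small $\e$, problem \eqref{NSC} has exactly one stationary solution $u^\e_\infty$. As $\e\to0$,
\begin{equation}\label{stat}
u^\e_\infty\to U_\infty\ \text{ in }L^2(D),\qquad
\e\|\nabla u^\e_\infty\|^2\to\int_M\kappa|a-U_\infty|^2\,dS.
\end{equation}
Moreover, for every $B>0$ there are $\e_0,c,C>0$ such that, if $\e\le\e_0$, every Leray--Hopf solution with $\|u(0)\|\le B$ satisfies
\begin{equation}\label{attr}
\|u(t)-u_\infty^\e\|\le Ce^{-c\e^{1/2}t}\|u(0)-u_\infty^\e\|,\qquad t\ge0.
\end{equation}
\end{thm}

We call a family $(u_0^\e)$ \emph{well prepared} if it converges in $L^2$ and $u_0^\e$ is a stationary solution with wall velocity $a$ and some force $g_0^\e$, where $\sup_\e\|g_0^\e\|<\infty$. This is the usual requirement that the initial time derivative be bounded in $L^2$.

\begin{thm}\label{T3}
Let $\alpha=\e$, and let $(u_0^\e)$ be well prepared with limit $u_0$. For all sufficiently small $\e$, the Leray--Hopf solution $u^\e$ with initial value $u_0^\e$ is unique and is a global strong solution. It satisfies
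\[
\sup_{t\ge0}\big(Y(u^\e(t))+\|\partial_tu^\e(t)\|\big)\le C,\qquad
\lim_{\e\to0}\,\sup_{t\ge0}\|u^\e(t)-U(t)\|=0,
\]
where $U$ solves \eqref{lim} with $U(0)=u_0\in\G$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item The condition $\alpha\to0$ reads $\mathrm{Ro}\ll E^{1/2}$. This is the whole range in which the nonlinear term is formally negligible on the spin-up time scale.
\item By \eqref{stat}, the Ekman layer accounts for all of the dissipation at leading order. The equatorial and Stewartson layers contribute nothing at that order, however complicated $\Sigma$ is.
\item By Theorem \ref{T2}, each fixed $g_0\in L^2$ gives a well-prepared family. The corresponding limits form a translate of the domain of the generator of \eqref{lim}, so they are dense in $\mathcal H$. Theorem \ref{T3} therefore covers arbitrarily large data, also when $a=0$ and $g=0$.
\item If $D$ is strictly convex, the geostrophic fields have the form $f(H)\tau$ with $\tau=(\nabla^\perp H,\nabla^\perp H\cdot\nabla h_-)$. For $a=0$ and $g=0$, \eqref{lim} gives $U(t)=e^{-t\lambda(H)}U(0)$, where
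\[
\lambda(h)=\frac{\oint_{H=h}\sum_\pm(1+|\nabla h_\pm|^2)^{1/4}\,|\tau|^2|\nabla H|^{-1}\,ds}
{\sqrt2\,h\oint_{H=h}|\tau|^2|\nabla H|^{-1}\,ds}.
\]
In the geometry of \cite{CFG} this expression reduces to the rate found there.
\item We obtain no rate of convergence, and we do not treat $\alpha\sim1$. For ill-prepared data we prove convergence and \eqref{attr}, but not regularity. The exponent in \eqref{attr} is not claimed to be optimal.
\end{enumerate}
\end{rem}

The proof has two main ingredients. First, the pressure of a field in $\G$ maps $\Sigma$ to a null set. This lets us approximate the field by geostrophic fields that vanish near all singular columns, and so identify the limit. Second, a localized helicity balance shows that stationary solutions cannot concentrate at scales up to $\e^{1/2}$, while perturbations carry little energy at larger horizontal scales.

Sard-type theorems were used for stationary flows, in a different way, by Korobkov, Pileckas and Russo \cite{KPR}. The reduction to the kernel of a large skew operator parallels \cite{BHN,CKRZ}. We also use Hopf's extension, the commutator identity of Constantin, E and Titi \cite{CET}, and de Rham's idea of smoothing by an average of diffeomorphisms.

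Section \ref{S2} contains the estimates and the analysis of $\G$ and of the Ekman layer. The theorems are deduced in Section \ref{S3}.

\section{Preliminaries}\label{S2}

Throughout, $\e$ and $\alpha$ are small. Constants may depend on $D$, on $a$ and on the bounds assumed in each statement, but not on $\e$. Fields are extended by zero outside $D$, although the gradient of a field in $H^1(D)$ is taken in $D$. We write $d(x)=\dist(x,\R^3\setminus D)$, and $\rho_r$ is a standard mollifier on $\R^3$ supported in $|x|<r$. We use the norms
\[
\|\varphi\|_\e^2=Y(\varphi)^2+\e^{-1}\|\varphi\|^2,\qquad
\|f\|_{\e,*}=\sup_{\varphi\in V}\frac{|f(\varphi)|}{\|\varphi\|_\e},\qquad
\|u\|_X=\|u\|_{L^\infty_{x_3}L^2_{x'}}.
\]
Sobolev's inequality, and Ladyzhenskaya's inequality on horizontal planes, give
\begin{equation}\label{Lad}
\|\varphi\|_3\le C\|\varphi\|_\e\quad(\varphi\in H^1(D)),\qquad
\e^{1/2}\|w\|_4^2\le C\|w\|_XY(w)\quad(w\in H^1_0(D)).
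\end{equation}
If $u\in H^1(D)$ has trace $a$, integration along normals gives
\begin{equation}\label{Har}
\|u\|_{L^2(d<Z\e)}\le CZ\e^{1/2}(1+Y(u)),\qquad Z\ge1.
\end{equation}
For $u\in H^1_0(D)$ the term $1$ can be omitted.

Fix $\beta_0\in C_c^\infty([0,1))$ with $\beta_0(0)=0$ and $\beta_0'(0)=1$. For a tangent field $c$ on $M$, extend $n\times c$ constantly along normals and put $\mathcal Bc=\curl(\e\beta_0(d/\e)\,n\times c)$. This field is solenoidal, has trace $c$, is supported in $\{d\le\e\}$, and satisfies
\begin{equation}\label{lift}
\|\mathcal Bc\|_\e\le C\big(\|c\|_{L^2(M)}+\e^2\|c\|_{H^2(M)}\big).
\end{equation}
From now on $b=\mathcal Ba$, so that $|b|+\e|\nabla b|\le C$. For $u\in b+V$ we have $(u\cdot\nabla u,b)=-(u\cdot\nabla b,u)$, and \eqref{Har} yields
\begin{equation}\label{Wb}
|\W(u,b)|\le C(1+Y(u))+C\alpha(1+Y(u))^2.
\end{equation}

\subsection{A flux estimate and bounds for stationary solutions}

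For $\omega\in\R$ and $y\in\mathbb C^3$, let $T_\omega y=i\omega y+e_3\times y$ and $Q_\omega y=y-i\omega\,e_3\times y$.

\begin{lem}\label{flux}
Let $|\omega|\le1$ and $w\in H^1_0(D;\mathbb C^3)$. Put $Y=Y(w)$, $K=\|\e^{-1}T_\omega w\|_{\e,*}$ and $v=\rho_\e*w$. For every bounded Lipschitz function $\chi(x_3)$,
\begin{equation}\label{fl}
\Big|\int\chi'\,Q_\omega v\cdot\bar v\Big|\le C\|\chi\|_\infty\big\{Y(Y+K)+\|\Div w\|\,\|w_3\|\big\}+C\e^{1/2}K\|\chi'v\|.
\end{equation}
In particular, if $\omega=0$ and $w\in V$, then
\begin{equation}\label{fl0}
\|w\|^2\le CY(Y+K),\qquad \|w\|_X\le C(Y+K).
\end{equation}
\end{lem}

\begin{proof}
By the Hahn--Banach theorem, there is $f\in H^{-1}(\R^3)$ that agrees with $T_\omega w$ on $V$ and satisfies $|f(\varphi)|\le\e K\|\varphi\|_\e$ on $H^1(\R^3)$. Then $k=\rho_\e*f$ obeys $\|k\|+\e\|\nabla k\|\le C\e^{1/2}K$. Since $\curl(T_\omega w-f)=0$ in $D$, we can write
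\[
i\omega\curl v-\partial_3v+e_3\Div v=\curl T_\omega v=\curl k+k',
\]
where $k'$ is supported in $\{d\le\e\}$ and $\|k'\|\le C\e^{-1/2}(Y+K)$. Integration by parts gives
\[
2\operatorname{Re}(i\omega\curl v-\partial_3v,\chi v)=\int\chi'\,Q_\omega v\cdot\bar v.
\]
We estimate $(\curl k,\chi v)$ by $C\|k\|\|\nabla(\chi v)\|$. For $(k',\chi v)$ we use $\|v\|_{L^2(d\le\e)}\le C\e^{1/2}Y$, which follows from \eqref{Har}. This proves \eqref{fl}.

Now let $\omega=0$ and $w\in V$. Note that $\|w-v\|\le C\e^{1/2}Y$ and $\e^{1/2}\|v\|\le CY$. The choice $\chi=x_3$ near $\overline D$ gives the first bound in \eqref{fl0}. The choice $\chi'=\e^{-1}1_{(s,s+\e)}$ gives $\|w\|_{L^2(s<x_3<s+\e)}\le C\e^{1/2}(Y+K)$. The trace inequality in this slab then gives the second bound.
\end{proof}

\begin{lem}\label{apriori}
Let $0\le\alpha\le\e$ and $\|g\|\le B$. Every stationary solution satisfies
\begin{equation}\label{ap}
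Y(u)+\|u\|_X+\e^{1/2}\|u\|_4^2\le C.
\end{equation}
Let $1\le\lambda\le\e^{-1/2}$ and $v=\rho_{\lambda\e}*u$. Then $\|u-v\|\le C\lambda\e^{1/2}$ and $Y(v)\le C$. For every bounded Lipschitz function $W$ that vanishes on $\{d\le\lambda\e\}$,
\begin{equation}\label{loc}
\Big|\int\partial_3W\,|v|^2\Big|\le C\lambda^{-1}Y(Wv).
\end{equation}
\end{lem}

\begin{proof}
Put $w=u-b$ and $Y=Y(u)$. As functionals on $V$,
\[
\e^{-1}e_3\times w=\e\Delta u-\alpha u\cdot\nabla u-\e^{-1}e_3\times b+g.
\]
Since $\e\|u\cdot\nabla u\|_{3/2}\le C(1+Y)^2$, Lemma \ref{flux} applies with $K\le C(1+Y)^2$. Thus $\|w\|\le C(1+Y)^{3/2}$. Testing the equation with $w$ gives
\begin{equation}\label{en}
Y^2=\W(u,b)+(g,u-b).
\end{equation}
By \eqref{Wb} we get $Y\le C$, and \eqref{ap} follows from \eqref{fl0} and \eqref{Lad}.

The bounds for $u-v$ and $Y(v)$ follow from $u=w+b$ and $\|b\|\le C\e^{1/2}$. On $\{d>\lambda\e\}$, the curl of the mollified equation reads $\partial_3v=\curl k$, where
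\[
k=-\e^2\Delta v+\alpha\e\Div\rho_{\lambda\e}*(u\otimes u)-\e\rho_{\lambda\e}*g.
\]
By \eqref{ap}, $\|k\|\le C\e^{1/2}/\lambda$. Multiplying by $Wv$ and integrating proves \eqref{loc}.
\end{proof}

\subsection{Approximation of geostrophic fields}

For $u\in L^2_\sigma$ and $A\in C^\infty(\overline D)$, the identity $\curl A\times e_3=\partial_3A-\nabla A_3$ gives
\begin{equation}\label{cor}
(e_3\times u,\curl A)=(u,\partial_3A).
\end{equation}
Suppose that $U\in L^2_\sigma$ and $\partial_3U=0$. The interior ball condition shows that $H\ge c|n_3|$ at both ends of a column. Hence $n_3U\in L^2(M)$, and integration along columns gives
\begin{equation}\label{col}
(U,\partial_3A)=\int_Mn_3\,U\cdot A\,dS.
\end{equation}
As $U$ is solenoidal and tangent to $M$, its horizontal part $U'$ satisfies
\begin{equation}\label{red}
\Div U'=0,\qquad U'\cdot\nabla H=0,\qquad U_3=U'\cdot\nabla h_-\qquad\text{on }\Cc.
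\end{equation}
Conversely, an $L^2$ solution of \eqref{red} with compact support in $\Cc$ defines a field in $L^2_\sigma$ with $\partial_3U=0$. We denote the space of these fields by $\mathcal F$.

\begin{prop}\label{dens}
The space $\G\cap\mathcal F$ is dense in $\G$. If \eqref{N} holds, so is $\G\cap\mathcal F\cap C^\infty(\overline D)$.
\end{prop}

\begin{proof}
Let $U\in\G$ and $e_3\times U=-\nabla\psi$. Then $\partial_3\psi=0$ and $U'=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$.

\emph{Step 1: the values of $\psi$ on $\Sigma$.}
By \eqref{cor} and \eqref{col},
\[
\int_M\psi\,n\cdot\curl A\,dS=(\nabla\psi,\curl A)=-\int_Mn_3U\cdot A\,dS.
\]
So the trace of $\psi$ belongs to $H^1(M)$, and $|\nabla_M\psi|=|n_3U|$. In terms of the finite measure $\mu=\kappa|U|^2dS$, this means $|\nabla_M\psi|^2dS=\sqrt2\,|n_3|^{3/2}d\mu$.

Let $\psi_{y,s}$ be the mean of $\psi$ over the geodesic disc $\Delta(y,s)\subset M$. For $y'\in\Delta(y,s)$ and $s/2\le s'\le s$, Poincar\'e's inequality gives
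\[
|\psi_{y,s}-\psi_{y',s'}|\le C\|\nabla_M\psi\|_{L^2(\Delta(y,2s))}.
\]
Put $\Sigma_1=\Sigma$ and $\Sigma_2=\Sigma\cap\{\nabla_Mn_3=0\}$. If $y\in\Sigma_j$, then $|n_3|\le Cs^j$ on $\Delta(y,s)$. Summing over dyadic radii, we find that $\psi^*(y)=\lim_{s\to0}\psi_{y,s}$ exists for every $y\in\Sigma$, and that
\begin{equation}\label{osc}
|\psi^*(y)-\psi^*(y')|\le Cs^{3j/4}\mu(\Delta(y,3s))^{1/2}\qquad(y,y'\in\Sigma_j,\ y'\in\Delta(y,s)).
\end{equation}
In particular, $\mathcal Z=\psi^*(\Sigma)$ is compact.

We claim that $\mathcal Z$ is a null set. Cover $\Sigma_2$ by $O(s^{-2})$ discs of radius $s$, centered on $\Sigma_2$, whose triples have bounded overlap. By \eqref{osc} and the Cauchy--Schwarz inequality, $|\psi^*(\Sigma_2)|\le Cs^{3/2}s^{-1}\to0$. The set $\Sigma\setminus\Sigma_2$ is a countable union of compact smooth arcs. Each arc is covered in the same way by $O(s^{-1})$ discs, so its image has measure at most $Cs^{3/4}s^{-1/2}\to0$.

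\emph{Step 2: the other singular columns.}
Consider the compact set $S=\{n_3\le0\}\setminus\Cc\subset M$. We claim that, for every $y\in S$, the means $\psi_{y,s}$ converge to a point of $\mathcal Z$. It remains to treat the case in which $n_3(y)<0$ and the upper end of the column above $y$ lies in $\Sigma$.

Choose coordinates in which this upper end is the origin and $n(0)=-e_1$. Near the origin, $D=\{x_1>\phi(x_2,x_3)\}$ with $|\nabla\phi|\le1$. Since the column lies in $D$, we have $\phi(0,x_3)<0$ for small $x_3<0$. Hence the points near the origin with $x_1>|x_2|$ and $x_3<0$ lie in $D$.

Let $E_s\subset\{x_1>|x_2|\}$ be the planar disc with center $(s,0)$ and radius $s/2$. For small $s$, the vertical segments over $E_s$ that run from the sheet of $M$ through $y$ up to the height $0$ lie in $D$. Therefore the mean $m_s$ of $\psi$ over $E_s\times(-s,0)$ equals the mean over $E_s$ of its trace on that sheet. Poincar\'e's inequality on $M$ gives $m_s-\psi_{y,s}\to0$. The scaled trace and Poincar\'e inequalities in $D\cap\{|x|<3s\}$ give
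\[
|m_s-\psi_{0,s}|^2\le\frac Cs\int_{D\cap\{|x|<3s\}}|U|^2\,dx\le C\int_{\Cc\cap\{|x'|<3s\}}|U|^2\,dx'\to0,
\]
because $\int_\Cc|U|^2dx'\le C\|U\|_\G^2$. Thus $\psi_{y,s}\to\psi^*(0)$.

\emph{Step 3: truncation.}
Let $G:\R\to[0,1]$ be smooth with bounded derivative, and let it vanish near $\mathcal Z$. For $y\in S$ and small $s$, Fubini's theorem and Poincar\'e's inequality provide $r\in(s/2,s)$ with
\[
\sup_{\partial\Delta(y,r)}|\psi-\psi_{y,s}|^2
\le C\int_{\partial\Delta(y,r)}\big(r|\nabla_M\psi|^2+r^{-1}|\psi-\psi_{y,s}|^2\big)
\le C\int_{\Delta(y,s)}|\nabla_M\psi|^2.
\]
By Step 2, $G(\psi)=0$ on this circle if $s$ is small. Cover $S$ by finitely many such discs, of radius at most $s_0$, and let $O$ be the complement of their union. Removing a disc from $G(\psi)$ leaves a function in $H^1(M)$, and $\Theta=1_OG(\psi)$ is the minimum of these functions. Thus $\Theta\in H^1(M)$ and $\nabla\Theta=1_OG'(\psi)\nabla\psi$.

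The restriction of $\Theta$ to $\Cc$ has compact support, and $\Div(\Theta U')=\nabla\Theta\cdot\nabla^\perp\psi=0$. Hence $\Theta U\in\mathcal F$. Let $s_0\to0$, and then let $G\to1_{\R\setminus\mathcal Z}$. Since $\mathcal Z$ is null, $\nabla\psi$ vanishes almost everywhere on $\Cc\cap\psi^{-1}(\mathcal Z)$, and so does $U$. By dominated convergence, $\|\Theta U-U\|_\G\to0$.

\emph{Step 4: smoothing under \eqref{N}.}
Let $\Phi\in\mathcal F$. The values of $H$ at its critical points in the support of $\Phi$ form a compact null set. By \eqref{N}, the preimage of this set is null. Multiplication by a smooth function of $H$ preserves $\mathcal F$. We may therefore assume, after an approximation, that $\nabla H\ne0$ on the support of $\Phi$.

Then $\Phi'=f\nabla^\perp H$, where $f$ is locally an $L^2$ function of $H$. Average $f$ along the flow of $\nabla H/|\nabla H|^2$ against a mollifier in the flow parameter. Locally this is mollification in the variable $H$. It produces smooth elements of $\mathcal F$ that converge to $\Phi$.

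\emph{Step 5: exactness.}
For $\Phi\in\mathcal F$, the field $e_3\times\Phi$ is curl free. Gradients form a closed subspace of finite codimension in the curl-free $L^2$ fields. Let $\pi\Phi$ be the class of $e_3\times\Phi$ in the quotient. If $\Phi_k\in\mathcal F$ and $\Phi_k\to U$, then $\pi\Phi_k\to0$. Let $R$ be a linear right inverse of $\pi$ on the finite-dimensional space $\pi\mathcal F$. Then $\Phi_k-R\pi\Phi_k$ belongs to $\G\cap\mathcal F$ and converges to $U$. The same argument applies to $\mathcal F\cap C^\infty(\overline D)$.
\end{proof}

Without \eqref{N}, we use smooth fields that are only approximately geostrophic.

\begin{lem}\label{moll}
For $\Phi\in\G\cap\mathcal F$ there are $\Phi^\e\in C^\infty(\overline D)\cap L^2_\sigma$ such that $\Phi^\e\to\Phi$ in $L^2(D)$ and in $L^2(M)$, and
\[
Y(\Phi^\e)+\e^{1/2}\|\Phi^\e\|_\infty+\e\|\Phi^\e\|_{H^2(M)}
+\e^{-1}\dist_{L^2}\big(e_3\times\Phi^\e,\nabla H^1(D)\big)\to0.
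\]
\end{lem}

\begin{proof}
Let $\delta=\e^{1/2}$. Choose a radial $\varrho\in C_c^\infty(\R^2)$ with $\int\varrho=1$ and $\int|y|^2\varrho=0$, so that all its moments of orders one and two vanish. Near the support of $\Phi$ in $\Cc$, let $f^\delta$ denote convolution in $x'$ with $\delta^{-2}\varrho(\cdot/\delta)$.

Write $v=\Phi'=\nabla^\perp\psi$ and $q=\nabla^\perp H$, and set
\[
m=(\psi q)^\delta-\psi^\delta q^\delta-(H^\delta-H)v^\delta.
\]
Both $m$ and $\psi^\delta-\psi$ vanish outside a $C\delta$-neighborhood of the support of $\Phi$, and we extend them by zero. Since $\Div(\psi q)=-v\cdot\nabla H=0$ and $\Div(\psi^\delta q^\delta)=-v^\delta\cdot\nabla H^\delta$, we have
\[
\Div m=v^\delta\cdot\nabla H=\Div(Hv^\delta).
\]
With $D_yf=f(\cdot-y)-f$, the identity of \cite{CET} reads
\[
(\psi q)^\delta-\psi^\delta q^\delta=\int\varrho(y)\,D_{\delta y}\psi\,D_{\delta y}q\,dy-(\psi^\delta-\psi)(q^\delta-q).
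\]
After division by $\delta^2$, the integral converges in $L^2$ to $\int\varrho(y)(y\cdot\nabla\psi)(y\cdot\nabla q)\,dy=0$. Also, $H^\delta-H=O(\delta^3)$ together with all its derivatives. Hence $\|m\|_{L^2}=o(\e)$. The definition of $m$ also gives $\|m\|_{H^1}+\delta\|m\|_{H^2}\le C$.

Consequently $\tilde v=v^\delta-m/H$ satisfies $\Div(H\tilde v)=0$, converges to $v$ in $L^2$, and obeys
\[
\delta\|\tilde v\|_{H^1}+\delta^2\|\tilde v\|_{H^2}\to0.
\]
By Agmon's inequality in two dimensions, $\delta\|\tilde v\|_\infty\to0$. Define
\[
\Phi^\e=\Big(\tilde v,\ \tilde v\cdot\nabla h_-+\frac{x_3-h_-}{H}\,\tilde v\cdot\nabla H\Big).
\]
This field is solenoidal and tangent to $M$, and $e_3\times\Phi^\e=-\nabla\psi^\delta-(m^\perp/H,0)$. All the assertions follow.
\end{proof}

\subsection{The Ekman layer}

The next proposition treats stationary solutions and time averages together. In it, $\langle\cdot\rangle$ denotes the average in $t$ with respect to a fixed probability density.

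\begin{prop}\label{weak}
Let $\e\to0$, with $\alpha$ as in Theorem \ref{T1}. Suppose that $u^\e(t)\in b+V$ for almost all $t$, and
\[
\big\langle\|u^\e\|^2+Y(u^\e)^2\big\rangle\le C,\qquad
\langle\W(u^\e,\varphi)\rangle=(g^\e,\varphi)\quad(\varphi\in V).
\]
Suppose also that $\langle u^\e\rangle\rightharpoonup U$ and $g^\e\rightharpoonup g^0$ in $L^2$. Then $U\in\G$ and
\begin{gather}
\int_M\Lambda(U-a)\cdot\Phi\,dS=(g^0,\Phi)\qquad(\Phi\in\G),\label{w1}\\
\langle\W(u^\e,b)\rangle\to\int_M\Lambda(a-U)\cdot a\,dS,\qquad
\int_M\kappa|a-U|^2dS\le\liminf\langle Y(u^\e)^2\rangle.\label{w2}
\end{gather}
\end{prop}

\begin{proof}
For a fixed smooth $\varphi\in V$, the equation gives $(e_3\times\langle u^\e\rangle,\varphi)=O(\e)$. So $U$ is geostrophic. For $\varphi\in H^1(D)\cap L^2_\sigma$, the quantity
\[
\sigma^\e(c)=\langle\W(u^\e,\varphi)\rangle-(g^\e,\varphi)
\]
depends only on the trace $c$ of $\varphi$.

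\emph{Step 1: the profile.}
Put $P^\e(y,\zeta)=\langle u^\e\rangle(y-\e\zeta n(y))$ for $y\in M$ and $\zeta>0$. Along a subsequence, $P^\e\rightharpoonup P$ in $L^2(M;H^1(0,Z))$ for every $Z$. We have $P(\cdot,0)=a$ and
\begin{equation}\label{lsc}
\int_M\int_0^\infty|\partial_\zeta P|^2\le\liminf\langle Y(u^\e)^2\rangle.
\end{equation}
Let $\phi\in C^\infty(\overline D)$ and $\beta\in C_c^\infty([0,\infty))$. Passing to the limit in $(\langle u^\e\rangle,\nabla(\phi\beta(d/\e)))=0$ shows that $P\cdot n=0$.

Let $c$ be a smooth tangent field, and let $A\in C^\infty(\overline D)$ extend $n\times c$. Take now $\beta$ with $\beta(0)=0$ and $\beta'\in C_c^\infty([0,\infty))$, and put
\[
\varphi^\e=\curl(\e\beta(d/\e)A)=\beta'(d/\e)\nabla d\times A+\e\beta(d/\e)\curl A.
\]
Its trace is $\beta'(0)c$, and $\|\varphi^\e\|\to0$. Its gradient is $O(\e^{-1})$ in a layer of width $O(\e)$, and bounded elsewhere. By \eqref{Har}, the nonlinear term $-\alpha\langle(u^\e\cdot\nabla\varphi^\e,u^\e)\rangle$ is $O(\alpha)$. The viscous term tends to $\iint\beta''\partial_\zeta P\cdot c$. By \eqref{cor} and \eqref{col}, the Coriolis term tends to
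\[
-\iint n_3\beta'\,P\cdot A+\beta(\infty)(U,\partial_3A)=-\iint n_3\beta'\,(P-U)\cdot(n\times c),
\]
where the double integrals are over $M\times(0,\infty)$. Therefore
\begin{equation}\label{prof}
\beta'(0)\,\sigma^\e(c)\to\iint\big\{\beta''\partial_\zeta P+\beta'\Lambda^2(P-U)\big\}\cdot c.
\end{equation}
Taking $\beta'(0)=0$, we obtain $\partial_\zeta^2P=\Lambda^2(P-U)$ for almost every $y$. Growing solutions are excluded by \eqref{lsc}. Hence
\begin{equation}\label{Ek}
P=U+e^{-\zeta\Lambda}(a-U),\qquad\int_0^\infty|\partial_\zeta P|^2d\zeta=\kappa|a-U|^2.
\end{equation}
This holds also on $\Sigma$, where $\Lambda=0$ and $P=a$. Thus $U\in\G$, and the inequality in \eqref{w2} holds. Taking $\beta'(0)=1$ in \eqref{prof} and integrating by parts gives
\begin{equation}\label{stress}
\sigma^\e(c)\to\int_M\Lambda(a-U)\cdot c\,dS.
\end{equation}
With $c=a$ this proves the rest of \eqref{w2}. The limits do not depend on the subsequence.

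\emph{Step 2: the limit equation.}
If $\Phi\in\G\cap\mathcal F$ is smooth, then $(e_3\times u^\e,\Phi)=0$ and $\sigma^\e(\Phi|_M)\to-(g^0,\Phi)$. Under \eqref{N}, equation \eqref{w1} now follows from \eqref{stress} and Proposition \ref{dens}.

Suppose instead that $\alpha=O(\e)$. Then $N=\alpha\langle u^\e\cdot\nabla u^\e\rangle$ satisfies $\|N\|_{3/2}\le C$ and $\|N\|_1\le C\e^{1/2}$. Computing $\sigma^\e(c)$ with $\varphi=\mathcal Bc$, and using \eqref{Lad}--\eqref{lift}, we get
\[
|\sigma^\e(c)|\le C\big(\|c\|_{L^2(M)}+\e^2\|c\|_{H^2(M)}\big).
\]
Let $\Phi\in\G\cap\mathcal F$, and take $\Phi^\e$ from Lemma \ref{moll}. For smooth tangent $c$, the last bound gives $\limsup|\sigma^\e(\Phi^\e|_M-c)|\le C\|\Phi-c\|_{L^2(M)}$. By \eqref{stress},
\[
\sigma^\e(\Phi^\e|_M)\to\int_M\Lambda(a-U)\cdot\Phi\,dS.
\]
On the other hand, we may compute with $\varphi=\Phi^\e$. By Lemma \ref{moll} and the bound on $\|N\|_1$, all three terms of $\langle\W(u^\e,\Phi^\e)\rangle$ tend to zero. So the same limit equals $-(g^0,\Phi)$. Proposition \ref{dens} completes the proof.
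\end{proof}

We measure concentration by
\[
\vartheta(u)=\e^{1/2}\|u\|_4^2+\e^{1/4}.
\]

\begin{prop}\label{strong}
Let $\alpha=\e\to0$, and let $u^\e$ be stationary solutions with forces $g^\e$. Assume that $u^\e\rightharpoonup U$ and $g^\e\rightharpoonup g^0$ in $L^2$, and that one of these convergences is strong. Then
\[
Y(u^\e)^2\to\int_M\kappa|a-U|^2dS,\qquad\vartheta(u^\e)\to0,\qquad\|u^\e-U\|\to0.
\]
\end{prop}

\begin{proof}
We write $u=u^\e$. By Lemma \ref{apriori}, Proposition \ref{weak} applies. From \eqref{en}, \eqref{w2} and \eqref{w1} with $\Phi=U$,
\[
Y(u)^2\to\int_M\Lambda(a-U)\cdot a\,dS+(g^0,U)=\int_M\kappa|a-U|^2dS.
\]
So equality holds in \eqref{lsc}. Apply lower semicontinuity separately to $\{d<Z\e\}$ and to its complement. It follows that $P^\e\to P$ strongly in $L^2(M;H^1(0,Z))$, and that $\e\int_{d>Z\e}|\nabla u|^2\to\int_M\int_Z^\infty|\partial_\zeta P|^2$. By Hardy's inequality, $(P-a)/\zeta\in L^2$, so $Z^{-2}\int_M\int_0^{3Z}|P|^2\to0$ as $Z\to\infty$. Hence
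\[
\gamma(Z)=\limsup_{\e\to0}\e^{1/2}\Big(\|\nabla u\|_{L^2(d>Z\e/2)}+\frac1{Z\e}\|u\|_{L^2(d<3Z\e)}\Big)\to0\quad(Z\to\infty).
\]

Let $Z\ge2$ and $\eta=\min\{1,(d/(Z\e)-1)_+\}$. By \eqref{Lad} and \eqref{ap}, $\limsup\e^{1/2}\|\eta u\|_4^2\le C\gamma(Z)$. Near the wall we use $\|u\|_6\le C\e^{-1/2}$. For every $m>0$,
\[
\e\int_{d<2Z\e}|u|^4\le\e m^2\|u\|^2+C\big\|P^\e1_{|P^\e|>m}\big\|_{L^2(M\times(0,2Z))}.
\]
Since $P^\e$ converges strongly, the last term tends to zero as $m\to\infty$, uniformly along the sequence. This proves $\vartheta(u)\to0$.

Finally, apply \eqref{loc} with $\lambda=1$ and $W=x_3\eta$. In the limit its right side is at most $C\gamma(Z)$. Since $\|u-v\|\le C\e^{1/2}$, replacing $v$ by $u$ on the left causes an error of the same size. We obtain
\[
\limsup_{\e\to0}\|u\|^2\le\int_Mx_3n_3\,\frac1Z\int_Z^{2Z}|P|^2\,d\zeta\,dS+C\gamma(Z).
\]
By \eqref{Ek} and dominated convergence, the right side tends to $\int_Mx_3n_3|U|^2dS=\|U\|^2$ as $Z\to\infty$. So $u\to U$ strongly.
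\end{proof}

\subsection{Estimates for perturbations}

In this subsection $\alpha=\e$. Let $|D'|$ be the Fourier multiplier $|\xi'|$, and put
\[
\tn w^2=Y(w)^2+\e^{1/2}\big\||D'|^{1/2}w\big\|^2,\qquad w\in H^1_0(D).
\]
The embedding $\dot H^{1/2}(\R^2)\subset L^4(\R^2)$ and interpolation give
\begin{equation}\label{tn}
c\,\e^{1/2}\|w\|^2\le\tn w^2\le2Y(w)^2+\|w\|^2.
\end{equation}

\begin{lem}\label{mult}
Let $u$ be a stationary solution with $\|g\|\le B$, and suppose that $\vartheta=\vartheta(u)\le1$. Then
\[
\e\int|u|^2|w|^2\le C\vartheta^{1/6}\,\tn w^2\qquad\text{for all }w\in H^1_0(D).
\]
\end{lem}

\begin{proof}
Put $m(r)=\sup_xr^{-1}\int_{|y-x|<r}|u|^2dy$ and $R_0=(\e/\vartheta)^{1/2}\le\e^{3/8}$. H\"older's inequality gives $m(r)\le C\vartheta(r/\e)^{1/2}$. We claim that also
\begin{equation}\label{Mor}
m(r)\le C(\e/r)^{1/10}+C(\vartheta r\e^{-1/2})^{1/3}\qquad(\e\le r\le R_0).
\end{equation}
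Take the center of the ball as the origin, and set
\[
\lambda=\min\big\{(r/\e)^{1/5},(\vartheta r\e^{-1/2})^{-2/3}\big\},\qquad
L=\lambda^{-2},\qquad R=\max\{r,L\e^{1/2}\}.
\]
Then $1\le\lambda\le\e^{-1/8}$ and $r\le R\le L$. We apply \eqref{loc} with $W=\chi_1(x')\chi_2(x_3)\eta$, where
\[
\chi_1=\min\{1,(2-|x'|/R)_+\},\qquad\eta=\min\{1,(d/(\lambda\e)-1)_+\}.
\]
The function $\chi_2$ depends on the slope of the wall. Let $\mathcal T=\{|x'|\le2R,\ |x_3|\le2L\}$. On $\mathcal T\cap\{0<d<2\lambda\e\}$ the oscillation of $\partial_3d$ is at most $CL$. So on this set either $\partial_3d\ge-CL$ everywhere or $\partial_3d\le CL$ everywhere.

In the first case, let $\chi_2$ rise linearly from $0$ to $1$ on $[-r,r]$, fall linearly to $0$ on $[r,r+L]$, and vanish elsewhere. In the second case, replace this function by $-\chi_2(-x_3)$. In both cases,
\[
\partial_3W\ge\frac{\eta}{2r}1_{|x|<r}-\frac1L1_{\mathcal T}-\frac{CL}{\lambda\e}1_{d<2\lambda\e}.
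\]
For $v=\rho_{\lambda\e}*u$, H\"older's inequality and \eqref{Har} give
\[
\int_{\mathcal T}|v|^2\le C\vartheta\e^{-1/2}RL^{1/2},\qquad\int_{d<2\lambda\e}|v|^2\le C\lambda^2\e.
\]
Using these bounds, $Y(v)\le C$ and $\|\chi_2'v\|\le Cr^{-1/2}\|u\|_X$, we find $Y(Wv)\le C\lambda^{1/2}$. Thus \eqref{loc} yields
\[
\frac1r\int_{|x|<r}\eta|v|^2\le C\big(\lambda^{-1/2}+\vartheta\lambda R\e^{-1/2}+\lambda^{-1}\big)
\le C\big(\lambda^{-1/2}+\vartheta\lambda r\e^{-1/2}\big).
\]
Passing from $\eta|v|^2$ to $|u|^2$ adds at most $C\lambda^2\e/r$. The choice of $\lambda$ now gives \eqref{Mor}.

We use the H\"older bound for $r\le\e\vartheta^{-5/3}$ and \eqref{Mor} for larger $r$. This gives $\sum_{j\ge0}m(2^{-j}R_0)\le C\vartheta^{1/6}$. The kernel of $(R_0^{-2}-\Delta)^{-1}$ is $e^{-|x|/R_0}/(4\pi|x|)$, so $\|(R_0^{-2}-\Delta)^{-1}|u|^2\|_\infty\le C\vartheta^{1/6}$. Schur's test for $|u|(R_0^{-2}-\Delta)^{-1}|u|$ then shows that
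\[
\int|u|^2|\varphi|^2\le C\vartheta^{1/6}\big(\|\nabla\varphi\|^2+R_0^{-2}\|\varphi\|^2\big),\qquad\varphi\in H^1(\R^3).
\]
This proves the required bound for the part of $w$ with $|\xi'|>1/R_0$. The remaining part $w_1$ satisfies
\[
\int|u|^2|w_1|^2\le\|u\|_X^2\|w_1\|^2_{L^2_{x_3}L^\infty_{x'}}\le CR_0^{-1}\big\||D'|^{1/2}w\big\|^2,
\]
and $\e/R_0=\vartheta^{1/2}\e^{1/2}$.
\end{proof}

We next show that rotation controls $\tn w$. The nonlinear term of a weak solution is square integrable in time only with values in $L^1(D)$. We therefore need a smoothing operator that preserves $V$.

Let $d_0\in C^\infty(\overline D)$ equal $d$ near $M$. For $j=1,2,3$, put $X_j=e_j\times\nabla d_0$, and choose a solenoidal $X_{3+j}\in C_c^\infty(D)$ that equals $e_j$ on $\{\nabla d_0=0\}$. These six fields are solenoidal and tangent to $M$, and they span at least a plane at each point of $\overline D$. Let $\phi_s$ be the time-one map of $\sum s_jX_j$. It is a volume-preserving diffeomorphism of $\overline D$. With $\operatorname{Av}$ the mean over $s\in[-\e^{1/2},\e^{1/2}]^6$, define
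\[
J\varphi=\operatorname{Av}\big[(D\phi_s\,\varphi)\circ\phi_s^{-1}\big].
\]
Then $J$ maps $V$ into $V$, and
\begin{equation}\label{J}
\|J\varphi\|_\e+\e^{1/2}\|J\varphi\|_\infty\le C\|\varphi\|_\e.
\end{equation}
The first bound is a change of variables. For the second, fix $x$ and choose $i,j$ with $|X_i(x)\times X_j(x)|\ge c$. When the other parameters are fixed, $(s_i,s_j)\mapsto\phi_s^{-1}(x)$ is a uniformly bi-Lipschitz parametrization of a Lipschitz graph. The trace inequality on this graph gives $|J\varphi(x)|^2\le C\e^{-1}\|\varphi\|\|\nabla\varphi\|$.

\begin{lem}\label{res}
Let $\omega\in\R$, and let $w\in V$ be complex valued. Suppose that $Y(w)\le A$ and
\[
|(\e^{-1}T_\omega w,J\varphi)|\le A\|\varphi\|_\e\qquad(\varphi\in V).
\]
Then $\tn w\le CA$, with $C$ independent of $\omega$.
\end{lem}

\begin{proof}
Write $T=T_\omega$ and $\tilde w=\operatorname{Av}[w\circ\phi_s]\in H^1_0(D)$. Since $\phi_s-\mathrm{id}=O(\e^{1/2})$ in $C^2$,
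\begin{equation}\label{tw}
Y(\tilde w)+\|\tilde w-w\|+\|\Div\tilde w\|+\|\tilde w-Jw\|\le CA.
\end{equation}
A change of variables gives $|(T\tilde w,\varphi)-(Tw,J\varphi)|\le C\e^{1/2}\|Tw\|\|\varphi\|$. Hence
\[
K=\|\e^{-1}T\tilde w\|_{\e,*}\le A+C\|Tw\|.
\]
We claim that the seminorm $\Gamma(w)=\|w_3\|+(1+|\omega|)^{-1}\|Tw\|$ satisfies $\Gamma(w)\le CA$. In the orthonormal eigenbasis of $e_3\times{}$, with $e_3$ as the middle vector,
\[
T=i\operatorname{diag}(\omega-1,\omega,\omega+1),\qquad Q_\omega=\operatorname{diag}(1-\omega,1,1+\omega).
\]

If $|\omega|\le1$, then $\Gamma(v)^2\le C(Q_\omega v,v)$ for every $v$. Apply \eqref{fl} to $\tilde w$, with $\chi=x_3$ near $\overline D$. By \eqref{tw} and $\|\tilde w_3\|\le\|w_3\|$, we get
\begin{equation}\label{Gam}
\Gamma(w)^2\le CA^2+CA\,\Gamma(w).
\end{equation}
If $|\omega|\ge1$, then $T/i$ is semidefinite. Using $\e\|Jw\|_\e\le CA$, we have
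\[
(1+|\omega|)\Gamma(\tilde w)^2\le C|(T\tilde w,\tilde w)|
\le C\e K\|Jw\|_\e+C\|Tw\|\|\tilde w-Jw\|\le CA(A+\|Tw\|).
\]
So \eqref{Gam} holds in this case too, and the claim follows.

Let $w^0$ be the sum of the vertical component of $w$ and its component along the horizontal eigenvector whose eigenvalue has modulus $1+|\omega|$. Then $\|w^0\|\le\Gamma(w)$. The other horizontal unit eigenvector $f$ satisfies $|\xi\cdot f|=|\xi'|/\sqrt2$. Therefore $\xi\cdot\hat w=0$ implies $|\xi'||\hat w|\le C|\xi||\hat w^0|$, and
\[
\e^{1/2}\int|\xi'||\hat w|^2\,d\xi\le CY(w)\|w^0\|\le CA^2.\qedhere
\]
\end{proof}

\begin{prop}\label{pert}
For every $B>0$ there are $\eta_0,C>0$ with the following property. Let $0<T\le\infty$ and $\nu\in\{0,1\}$. Let $u\in L^\infty(0,T;H^1(D))$ satisfy
\begin{equation}\label{small}
\e\int|u(t)|^2|w|^2\le\eta_0^2\,\tn w^2\qquad(w\in V,\ 0<t<T).
\end{equation}
Let $z\in C_w([0,T);L^2_\sigma)\cap L^2_{\rm loc}([0,T);V)$ be a weak solution of
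\[
\partial_tz-\e\Delta z+\e^{-1}e_3\times z+\e\Div(u\otimes z+z\otimes u)+\nu\e\,z\cdot\nabla z+\nabla q=0.
\]
Assume that $\nu\|z(0)\|\le B$ and that, for $t<T$,
\[
\tfrac12\|z(t)\|^2+\int_0^tY(z)^2\le\tfrac12\|z(0)\|^2+\e\int_0^t(z\cdot\nabla z,u).
\]
Then
\[
\sup_{t<T}\|z(t)\|^2\le3\|z(0)\|^2,\qquad\e^{1/2}\int_0^T\|z\|^2\le C\|z(0)\|^2.
\]
\end{prop}

\begin{proof}
Put $I(t)=\int_0^t\tn z^2$ and $\mathcal E(t)=\sup_{[0,t]}\|z\|^2+\int_0^tY(z)^2$. The energy inequality and \eqref{small} give
\begin{equation}\label{E1}
\mathcal E(t)\le2\|z(0)\|^2+3\eta_0I(t).
\end{equation}
Fix $t$, and let $\theta(s)=\min\{1,\e^{-1}\dist(s,\R\setminus(0,t))\}$ and $y=\theta z$. Define functionals $f(s)$ on $V$ by
\[
f(s)(\varphi)=\frac d{ds}(y,J\varphi)+\e^{-1}(e_3\times y,J\varphi).
\]
By \eqref{J}, $\e|(z\cdot\nabla z,J\varphi)|\le C\|z\|Y(z)\|\varphi\|_\e$. The equation and \eqref{small} therefore give
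\[
\|f(s)\|_{\e,*}\le C\big\{\e^{1/2}|\theta'|\|z\|+(1+\nu\|z\|)Y(z)+\eta_0\tn z\big\}.
\]
Take the Fourier transform in $s$. For almost every $\tau$, Lemma \ref{res} applies to $\hat y(\tau)$ with $\omega=\e\tau$ and $A=Y(\hat y(\tau))+\|\hat f(\tau)\|_{\e,*}$. All these norms are Hilbert norms, so Plancherel's theorem yields
\[
\int\tn y^2\,ds\le C(1+\nu\mathcal E(t))\mathcal E(t)+C\eta_0^2I(t).
\]
The part of $(0,t)$ where $\theta\ne1$ has measure at most $2\e$. By \eqref{tn}, it contributes at most $C\mathcal E(t)$ to $I(t)$. For small $\eta_0$ we conclude that
\begin{equation}\label{E2}
I(t)\le C_1(1+\nu\mathcal E(t))\mathcal E(t).
\end{equation}

Let $\delta>\|z(0)\|$ with $\nu\delta\le2B$. As long as $3\eta_0I\le\delta^2$, inequalities \eqref{E1} and \eqref{E2} give $\mathcal E\le3\delta^2$ and $I\le3C_1(1+12B^2)\delta^2$. If $\eta_0$ is small, this implies $3\eta_0I\le\delta^2/2$. Since $I$ is continuous and $I(0)=0$, these bounds hold on $[0,T)$. Let $\delta\downarrow\|z(0)\|$ and use \eqref{tn}.
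\end{proof}

\section{Proof of Theorems}\label{S3}

\subsection{Proof of Theorem \ref{T1}}

By \eqref{EI} and \eqref{Wb}, for small $\alpha$,
\[
\|u^\e(t)\|^2+\int_0^tY(u^\e)^2\le C(1+t)^2.
\]
Let $\tilde U$ be a weak limit of $u^\e$ along a subsequence. For $\sigma>0$, let $\langle\cdot\rangle_\sigma$ be the average with respect to $\sigma e^{-\sigma t}dt$. Averaging the equation shows that Proposition \ref{weak} applies with $g^\e=g+\sigma(u^\e(0)-\langle u^\e\rangle_\sigma)$. Hence $\langle\tilde U\rangle_\sigma\in\G$ and
\[
\sigma(\langle\tilde U\rangle_\sigma-u_0,\Phi)+\int_M\Lambda(\langle\tilde U\rangle_\sigma-a)\cdot\Phi\,dS=(g,\Phi)\qquad(\Phi\in\G).
\]
This coercive problem is also solved by $\langle U\rangle_\sigma$. Uniqueness for the Laplace transform gives $\tilde U=U$, which proves the weak convergence.

Next we average over a bounded interval $I=(t_1,t_2)$. The corresponding forces $g-(u^\e(t_2)-u^\e(t_1))/|I|$ are bounded in $L^2$. If $U_I$ is the mean of $U$ over $I$, then \eqref{w2} gives
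\[
|I|\int_M\kappa|a-U_I|^2\,dS\le\liminf\int_IY(u^\e)^2\,dt.
\]
Summing over finer and finer partitions, we obtain
\[
\Big\langle\int_M\kappa|a-U|^2dS\Big\rangle_1\le\liminf\langle Y(u^\e)^2\rangle_1.
\]
Averaging \eqref{EI} with $s=0$ gives
\[
\tfrac12\langle\|u^\e-b\|^2\rangle_1+\langle Y(u^\e)^2\rangle_1
\le\tfrac12\|u^\e(0)-b\|^2+\big\langle\W(u^\e,b)+(g,u^\e-b)\big\rangle_1.
\]
The energy identity for \eqref{lim} reads
\[
\tfrac12\langle\|U\|^2\rangle_1+\Big\langle\int_M\kappa|a-U|^2\Big\rangle_1
=\tfrac12\|\Pi u_0\|^2+\Big\langle\int_M\Lambda(a-U)\cdot a+(g,U)\Big\rangle_1.
\]
We subtract, and use \eqref{w2} and $\|b\|\to0$. This gives
\[
\limsup\big\langle\|u^\e\|^2-\|U\|^2\big\rangle_1\le\|u_0\|^2-\|\Pi u_0\|^2,
\]
which is \eqref{defect} in view of the weak convergence.\qed

\subsection{Proof of Theorem \ref{T2}}

The bound of Lemma \ref{apriori} is uniform in $\alpha\in[0,\e]$. The Leray--Schauder theorem therefore provides a stationary solution $u_\infty^\e$. By Proposition \ref{weak}, its only possible weak limit is $U_\infty$. Proposition \ref{strong} then gives \eqref{stat} and $\vartheta(u_\infty^\e)\to0$. By Lemma \ref{mult}, $u^\e_\infty$ satisfies \eqref{small} with any prescribed $\eta_0$ once $\e$ is small.

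Let $u$ be a Leray--Hopf solution with $\|u(0)\|\le B$, and put $z=u-u^\e_\infty$. Then $\|z(0)\|\le B'$, with $B'$ independent of $\e$. Use $u_\infty^\e$ as the extension in \eqref{EI}, and subtract the stationary equation tested with $z$. We obtain the energy inequality of Proposition \ref{pert}, starting from $s=0$ and from almost every $s>0$.

Apply that proposition with $\nu=1$ and the bound $2B'$. Starting from $0$, it gives $\|z\|\le2B'$ for all time. Starting from any admissible time $s$, it then gives
\begin{equation}\label{dec}
\sup_{t\ge s}\|z(t)\|^2\le3\|z(s)\|^2,\qquad\int_s^\infty\|z\|^2\le C\e^{-1/2}\|z(s)\|^2.
\end{equation}
Hence there is an admissible $s'$ with $4C\le\e^{1/2}(s'-s)\le8C$ and $\|z(s')\|\le\frac12\|z(s)\|$. Iteration proves \eqref{attr}.

Finally, every stationary solution is a Leray--Hopf solution, and its $L^2$ norm is bounded independently of $\e$ by Lemma \ref{apriori}. By \eqref{attr}, it equals $u^\e_\infty$ when $\e$ is small.\qed

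\subsection{Proof of Theorem \ref{T3}}

By Lemma \ref{apriori} and Proposition \ref{weak}, $u_0\in\G$. Choose $B>0$ with $\|g-g_0^\e\|\le B$.

The field $u-u_0^\e$ solves a Navier--Stokes system with zero initial and boundary values, the force $g-g_0^\e$, and lower-order terms with coefficient $u_0^\e\in H^1$. The classical local theory \cite{Te,So} gives a strong solution $u^\e$, which can be continued as long as its $H^1$ norm is bounded. On its interval of existence it coincides with every Leray--Hopf solution. The derivative $z=\partial_tu^\e$ is continuous in $L^2_\sigma$ and locally square integrable in $V$. It satisfies $\|z(0)\|\le B$, as well as the equation and the energy inequality of Proposition \ref{pert} with $u=u^\e$ and $\nu=0$. We continue $u^\e$ for all time as a Leray--Hopf solution.

Let $[0,T_\e)$ be the largest interval on which $u^\e$ is strong and $\|z\|<2B$. For $t<T_\e$, the field $u^\e(t)$ is a stationary solution with the force $g-z(t)$. So $Y(u^\e(t))\le C$ by Lemma \ref{apriori}. Consequently, if $T_\e<\infty$, the strong solution extends beyond $T_\e$ and $\|z(T_\e)\|=2B$.

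We claim that
\begin{equation}\label{claim}
\sup_{t<T_\e}\big\{\|u^\e(t)-U(t)\|+\vartheta(u^\e(t))\big\}\to0.
\end{equation}
It suffices to consider sequences $t_\e<T_\e$ with $t_\e\to t_*\in[0,\infty]$. The maps $u^\e:[0,t_\e]\to L^2$ are $2B$-Lipschitz, their initial values converge, and $u^\e\to U$ strongly in $L^2_{\rm loc}([0,\infty);L^2)$ by Theorem \ref{T1}. If $t_*<\infty$, it follows that $u^\e(t_\e)\to U(t_*)$.

If $t_*=\infty$, the same argument gives $u^\e(s)\to U(s)$ for each fixed $s$. By \eqref{dec} and \eqref{stat},
\[
\limsup\|u^\e(t_\e)-U_\infty\|\le\sqrt3\,\|U(s)-U_\infty\|,
\]
and the right side tends to zero as $s\to\infty$. In both cases $u^\e(t_\e)$ converges strongly, to the limit of $U(t_\e)$. Along a subsequence the forces $g-z(t_\e)$ converge weakly, so Proposition \ref{strong} gives $\vartheta(u^\e(t_\e))\to0$. This proves \eqref{claim}.

By \eqref{claim} and Lemma \ref{mult}, condition \eqref{small} holds on $[0,T_\e)$ for small $\e$. Proposition \ref{pert} gives $\|z\|\le\sqrt3\,B<2B$ on this interval. Therefore $T_\e=\infty$, and all the assertions follow.\qed

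\end{document}
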